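\documentclass{amsart}

\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\del}{\partial}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ptop}{p_{\max}}
\newcommand{\pbot}{p_{\min}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Broken trajectories and monotone Lagrangians]{Using broken trajectories to show that monotone Lagrangians have zero simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A closed spin Lagrangian submanifold of $\C^n$ can have arbitrarily large simplicial volume.  We show that if it is monotone, then its simplicial volume is zero, and that the same is true in $\C P^n$.  The proof reads broken trajectories as simplices, following Alpert, and uses trajectories through holomorphic discs to fill in the fundamental cycle modulo an amenable subgroup.
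\end{abstract}
\maketitle

\section{Introduction}

Let $(X, \omega)$ be a connected symplectic manifold of dimension $2n \geq 2$ that is closed or convex at infinity, and let $L$ be a closed, connected Lagrangian submanifold.  Each class in $\pi_2(X, L)$ has a symplectic area and an integer Maslov index $\mu$.  The Lagrangian is \textbf{\emph{monotone}} if the area is a fixed positive multiple of $\mu$.  Its \textbf{\emph{minimal Maslov number}} $N_L$ is the least positive value of $\mu$, or $\infty$ if there is none; when $L$ is orientable, $\mu$ is even and so $N_L \geq 2$.  We call $L$ \textbf{\emph{displaceable}} if some compactly supported Hamiltonian diffeomorphism moves it off itself, as is always the case in $\C^n$.  If $L$ is oriented, its \textbf{\emph{simplicial volume}} $\Vert L \Vert$ is the infimum of $\sum |r_i|$ over the real singular cycles $\sum r_i \sigma_i$ that represent its fundamental class~\cite{Gromov82}.

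Our main result says that this invariant obstructs monotone embeddings.

\begin{theorem}\label{main-thm}
Let $L$ be a closed, connected, spin, monotone Lagrangian submanifold of $X$.  Suppose that $X = \C^n$, or $X = \C P^n$, or $L$ is displaceable in $X$.  Then
\[\Vert L \Vert = 0.\]
\end{theorem}

For example, if $n \geq 2$ then no such $L$ has a map of nonzero degree to a hyperbolic manifold, whatever the rest of its topology may be.

Without monotonicity there is no bound of any kind on the simplicial volume.  We record this consequence of the flexibility results of Ekholm, Eliashberg, Murphy, and Smith, to show what any proof of Theorem~\ref{main-thm} has to rule out.

\begin{proposition}\label{contrast}
There is a sequence $L_1, L_2, \ldots$ of closed, connected, spin Lagrangian submanifolds of $\C^3$ such that $\Vert L_i \Vert \rightarrow \infty$.
\end{proposition}

\begin{proof}
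For every closed, orientable $3$-manifold $Y$, the connected sum $Y \# (S^1 \times S^2)$ has a Lagrangian embedding in $\C^3$~\cite{EEMS13}.  Let $Y_i$ be closed, oriented hyperbolic $3$-manifolds whose volumes tend to infinity, and let $L_i = Y_i \# (S^1 \times S^2)$.  Like every oriented $3$-manifold, $L_i$ is spin.  It has a map of degree $1$ to $Y_i$, so $\Vert L_i \Vert \geq \Vert Y_i \Vert$, and $\Vert Y_i \Vert$ is proportional to the volume of $Y_i$~\cite{Gromov82}.
\end{proof}

The method gives more than the vanishing of a norm.  Throughout the paper $\F$ is a field, and whenever $L$ is a Lagrangian we assume that \emph{either $L$ is oriented and has a fixed spin structure, or $\F = \Z/2$}.  We say that $L$ is \textbf{\emph{essential}} over $\F$ if the classifying map sends $[L]$ to a nonzero class in $H_n(\pi_1(L); \F)$.  Aspherical manifolds are essential, and so is the connected sum of an orientable aspherical manifold with any orientable manifold.  The following statement extends Audin's conjecture on the Maslov number of tori to all essential monotone Lagrangians.

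\begin{corollary}\label{essential}
Let $L \subset \C^n$ be a closed, connected, orientable, monotone Lagrangian that is essential over $\F$.
\begin{enumerate}
\item We have $N_L = 2$, and some finite cover of $L$ has fundamental group of the form $\Z \times H$.
\item Suppose that $\F = \Z/2$ and $n \geq 3$.  If $L = L_1 \# L_2$, then one of the two summands is simply connected and has the $\Z/2$-homology of a sphere.
\end{enumerate}
\end{corollary}

These statements belong to a line of results saying that Lagrangians in $\C^n$ cannot be too hyperbolic.  Viterbo and Eliashberg excluded orientable Lagrangians of negative sectional curvature; see~\cite[Section~1.7]{EGH00}.  Audin's conjecture was proved for monotone tori by Buhovsky~\cite{Buhovsky10} and for all tori by Cieliebak and Mohnke~\cite{CM18}.  Fukaya~\cite{Fukaya06} and Irie~\cite{Irie20} proved the conclusion of Corollary~\ref{essential}(1) for aspherical spin Lagrangians, monotone or not.  The closest work to ours is that of Damian and of Evans and K\k{e}dra.  Damian~\cite{Damian12, Damian15} lifted Floer homology to the universal cover $\widetilde{L}$ of a monotone Lagrangian.  He used it to find discs of Maslov index $2$ under hypotheses on $H_*(\widetilde{L})$, such as vanishing in odd degrees, and to exclude many connected sums of odd dimension.  Evans and K\k{e}dra~\cite{EK14} observed that in this situation a circle bundle maps to $L$ with nonzero degree, which forces $\Vert L \Vert = 0$.  Their work and Damian's also show that orientable monotone Lagrangians in $\C^3$ are products $S^1 \times \Sigma$.  To our knowledge it has remained open, for $n \geq 4$, whether a monotone Lagrangian in $\C^n$ can have positive simplicial volume when nothing is assumed about its universal cover.  Theorem~\ref{main-thm} settles this for spin manifolds.  We do not know whether the spin hypothesis can be removed, nor whether $\C P^n$ can be replaced by an arbitrary Fano manifold.

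The idea comes from Alpert's theorem~\cite{Alpert16} that a Morse-Smale flow on a closed, oriented, aspherical $n$-manifold $L$ has at least $\Vert L \Vert$ broken trajectories with $n$ parts (see also~\cite{CS19}).  She constructs a fundamental cycle with one simplex for each such trajectory, and discards all other simplices using Gromov's amenable reduction~\cite{Gromov09}.  An ordinary trajectory cannot break into more than $n$ parts, because each part lowers the index.  On a monotone Lagrangian, however, a trajectory may pass through holomorphic discs, and then the index goes up.  We show that the resulting broken trajectories with $n+1$ parts form an $(n+1)$-chain, which bounds the cycle of $n$-part broken trajectories when Floer homology vanishes.  The only error terms come from discs of Maslov index $2$, and they lie in an amenable normal subgroup, so simplicial volume does not see them.

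Section~\ref{simplices} turns broken trajectories into chains; it involves no symplectic geometry.  Section~\ref{floer} collects what we need about holomorphic discs and identifies the amenable subgroup.  In Section~\ref{end} we combine the two into a lower bound for the dimension of Floer homology, and deduce Theorem~\ref{main-thm} and Corollary~\ref{essential}.

\section{Broken trajectories as simplices}\label{simplices}

In this section $L$ is any closed, connected manifold of dimension $n \geq 1$, oriented unless $\F = \Z/2$, and $\pi = \pi_1(L, x_0)$.  Choose a Morse function $f$ with exactly one local minimum $\pbot$ and one local maximum $\ptop$, and a metric for which the flow of $-\nabla f$ is Morse-Smale.  For each critical point $p$ choose a path $\sigma_p$ from $x_0$ to $p$.  A path $\tau$ from $p$ to another critical point $q$, or to $p$ itself, then has a \textbf{\emph{label}}
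\[g(\tau) = [\sigma_p \, \tau \, \sigma_q^{-1}] \in \pi.\]
We concatenate paths from left to right, so that $g(\tau \tau') = g(\tau) g(\tau')$.

Let $\rho : \pi \rightarrow G$ be a homomorphism, and let $\alpha : L \rightarrow BG$ be a map inducing it.  The \textbf{\emph{Morse matrix}} has entries in the group ring $\F[G]$.  If $\ind(q) = \ind(p) - 1$ we set
\[m(p, q) = \sum_{\tau} \sign(\tau)\, \rho(g(\tau)),\]
where $\tau$ runs over the flow lines from $p$ to $q$ with their usual signs, and otherwise we set $m(p, q) = 0$.  The free left $\F[G]$-module on the critical points, with differential $p \mapsto \sum_q m(p, q) q$, is the cellular chain complex with coefficients in $\F[G]$ of the handle decomposition given by $f$.  Let $\varepsilon : \F[G] \rightarrow \F$ send every group element to $1$.  Applying $\varepsilon$ gives the ordinary Morse complex, in which $\pbot$ represents a point and $\ptop$ represents $[L]$.  Hence, for all $p$ and $q$,
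\begin{equation}\label{ends}
\varepsilon(m(p, \pbot)) = 0 \quad \text{and} \quad \varepsilon(m(\ptop, q)) = 0.
\end{equation}

An \textbf{\emph{upward deformation}} of the Morse matrix is a matrix $d(p, q) \in \F[G]$, indexed by the critical points, that satisfies two conditions.
\begin{itemize}
\item The \emph{Morse} condition: $d(p, q) = m(p, q)$ whenever $\ind(q) \leq \ind(p)$.
\item The \emph{square} condition: $\sum_q d(p, q)\, d(q, r) = 0$ for all $p$ and $r$.
\end{itemize}
Thus we may add new trajectories, provided that each of them raises the index.  Let $V$ be the $\F$-vector space with the critical points as basis, and define $\bar{d} : V \rightarrow V$ by
\[\bar{d} p = \sum_q \varepsilon(d(p, q))\, q.\]
The \emph{square} condition gives $\bar{d}^{\,2} = 0$, so there is an ungraded homology $H(V, \bar{d})$.  In general it is smaller than $H_*(L; \F)$.  The following lemma, which the rest of the section proves, says how much must survive.

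\begin{lemma}\label{simplices-goal}
For every upward deformation $d$ of the Morse matrix, we have $\dim H(V, \bar{d}) \geq r(\alpha)$, where
\[r(\alpha) = \sum_{k = 0}^n \rank \Big( H^k(G; \F) \xrightarrow{\ \alpha_*[L] \, \cap \ } H_{n-k}(G; \F) \Big).\]
In particular, if $H(V, \bar{d}) = 0$, then $\alpha_*[L] = 0$ in $H_n(G; \F)$.
\end{lemma}

We compute the homology of $G$ with the bar complex $C_*(G)$.  The space $C_k(G)$ has as basis the $k$-simplices $[g_1 | \cdots | g_k]$, where $g_i \in G$.  We extend this symbol $\F$-multilinearly to entries $a_i \in \F[G]$, and then the boundary is
\begin{equation}\label{bar}
\begin{aligned}
\del [a_1 | \cdots | a_k] = {} & \varepsilon(a_1) [a_2 | \cdots | a_k] + \sum_{i = 1}^{k-1} (-1)^i [a_1 | \cdots | a_i a_{i+1} | \cdots | a_k] \\
& + (-1)^k \varepsilon(a_k) [a_1 | \cdots | a_{k-1}].
\end{aligned}
\end{equation}
The cap product with a $k$-cocycle $c : C_k(G) \rightarrow \F$ is given, up to a sign convention that does not affect ranks, by
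\[[a_1 | \cdots | a_{k+j}] \cap c = c([a_1 | \cdots | a_k]) \, [a_{k+1} | \cdots | a_{k+j}].\]

A broken trajectory with $k$ parts has $k$ labels, and so it determines a $k$-simplex.  We add up these simplices over all broken trajectories that start at $p$, remembering where each one ends.  That is, we define $\Psi_k : V \rightarrow C_k(G) \otimes V$ by
\[\Psi_k(p) = \sum_{p_1, \ldots, p_k} [d(p, p_1) | d(p_1, p_2) | \cdots | d(p_{k-1}, p_k)] \otimes p_k,\]
with $\Psi_0(p) = [\ ] \otimes p$.  The sum is finite, and it can be nonzero for $k > n$.  Formulas of this kind are familiar from the theory of twisting cochains~\cite{Brown59}, which Barraud and Cornea brought into Morse and Floer theory~\cite{BaC07}.

Let $e : V \rightarrow \F$ be the coefficient of $\pbot$.  We use two maps obtained from $\Psi_k$:
\[\Phi_k = (1 \otimes e) \Psi_k : V \rightarrow C_k(G), \qquad T_c = (c \otimes 1) \Psi_k : V \rightarrow V,\]
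where $c$ is a $k$-cocycle.  So $\Phi_k(p)$ is the sum of the $k$-part broken trajectories from $p$ to the minimum.

\begin{lemma}\label{faces}
For all $j, k \geq 0$, every $k$-cocycle $c$, and every $v \in V$, we have
\begin{enumerate}
\item $\del \Phi_{k+1}(v) = \Phi_k(\bar{d} v)$;
\item $T_c(\bar{d} v) = (-1)^k \, \bar{d}\, T_c(v)$;
\item $\Phi_j(T_c(v)) = \Phi_{k+j}(v) \cap c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply~\eqref{bar} to each term of $\Psi_{k+1}(p)$.  The first faces add up to $\Psi_k(\bar{d} p)$.  For $1 \leq i \leq k$, the $i$th faces cancel: the point $p_i$ appears in them only in the entry $d(p_{i-1}, p_i)\, d(p_i, p_{i+1})$, where $p_0 = p$, and the sum of this entry over $p_i$ is zero by the \emph{square} condition.  The last faces add up to $(-1)^{k+1} (1 \otimes \bar{d}) \Psi_k(p)$.  Therefore
\begin{equation}\label{master}
(\del \otimes 1) \Psi_{k+1} = \Psi_k \bar{d} + (-1)^{k+1} (1 \otimes \bar{d}) \Psi_k.
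\end{equation}

Since $\pbot$ has index $0$, the \emph{Morse} condition gives $d(p, \pbot) = m(p, \pbot)$ for every $p$, and then~\eqref{ends} gives $e \bar{d} = 0$.  So applying $1 \otimes e$ to~\eqref{master} proves (1).  Since $c \del = 0$, applying $c \otimes 1$ to~\eqref{master} proves (2).  For (3), both sides are obtained by summing over $p_1, \ldots, p_{k+j}$ with $p_{k+j} = \pbot$, evaluating $c$ on the first $k$ entries, and keeping the simplex formed by the last $j$ entries.
\end{proof}

Next we look at the broken trajectories from the maximum to the minimum.  The shortest ones do not involve the deformation at all.

\begin{lemma}\label{fundamental}
We have $\bar{d} \ptop = 0$, and $\Phi_j(\ptop) = 0$ for $j < n$.  The chain $\Phi_n(\ptop)$ is a cycle representing $\alpha_*[L]$.
\end{lemma}

\begin{proof}
No critical point has index greater than $n$, so $d(\ptop, q) = m(\ptop, q)$ for all $q$, and $\bar{d} \ptop = 0$ by~\eqref{ends}.  By the \emph{Morse} condition, $d(p, q) \neq 0$ implies $\ind(q) \geq \ind(p) - 1$.  Thus it takes at least $n$ steps to go from $\ptop$ to $\pbot$, and if there are exactly $n$ steps then each lowers the index by $1$.  This shows that $\Phi_j(\ptop) = 0$ for $j < n$, and that $\Phi_n(\ptop)$ is unchanged if we replace $d$ by $m$.

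Let $E_*$ be the bar resolution of $\F$ over $\F[G]$.  It is the free left $\F[G]$-module on the symbols $[g_1 | \cdots | g_k]$, with the boundary~\eqref{bar} except that the first term is $a_1 [a_2 | \cdots | a_k]$.  We have $C_*(G) = \F \otimes_{\F[G]} E_*$.  For a critical point $p$ of index $k \geq 1$, set
\[\widetilde{\Phi}(p) = \sum_{p_1, \ldots, p_{k-1}} [m(p, p_1) | \cdots | m(p_{k-1}, \pbot)] \in E_k,\]
and set $\widetilde{\Phi}(\pbot) = [\ ]$.  In $\del \widetilde{\Phi}(p)$ the inner faces cancel because the Morse differential has square zero, and the last faces vanish by~\eqref{ends}.  What is left is
\[\del \widetilde{\Phi}(p) = \sum_q m(p, q)\, \widetilde{\Phi}(q).\]
So $\widetilde{\Phi}$ extends to an $\F[G]$-linear, augmentation-preserving chain map from the cellular complex of $L$ to $E_*$.  The map $\alpha$ induces another such chain map.  Because the source is free and the target is a resolution, the two are chain homotopic~\cite[Lemma~I.7.4]{Brown82}.  After tensoring with $\F$, they send the fundamental cycle $\ptop$ to $\Phi_n(\ptop)$ and to a representative of $\alpha_*[L]$, respectively.
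\end{proof}

Over $\mathbb{R}$, the cycle $\Phi_n(\ptop)$ is a sum of simplices with coefficients $\pm 1$, one for each $n$-part broken Morse trajectory.  So Lemma~\ref{fundamental} is an algebraic form of the theorem of~\cite{Alpert16}.  What we gain from the deformation is that if $\ptop = \bar{d} v$, then this cycle is the boundary of $\Phi_{n+1}(v)$.  The cap products refine that observation.

\begin{proof}[Proof of Lemma~\ref{simplices-goal}]
For each $k$, choose $k$-cocycles $c_{k, 1}, c_{k, 2}, \ldots$ such that the classes $\alpha_*[L] \cap [c_{k, i}]$ form a basis for the image of the cap product in $H_{n-k}(G; \F)$.  There are $r(\alpha)$ cocycles in all.  Set $v_{k, i} = T_{c_{k, i}}(\ptop)$.  By Lemma~\ref{faces}(2) and Lemma~\ref{fundamental}, we have $\bar{d} v_{k, i} = 0$.  We show that these cycles are linearly independent in $H(V, \bar{d})$.

Suppose that $\sum \lambda_{k, i} v_{k, i} = \bar{d} v$ with coefficients not all zero, and let $\ell$ be the largest value of $k$ for which some $\lambda_{k, i}$ is nonzero.  Apply $\Phi_{n - \ell}$ to both sides.  By Lemma~\ref{faces}(3),
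\[\Phi_{n - \ell}(v_{k, i}) = \Phi_{n - \ell + k}(\ptop) \cap c_{k, i},\]
which vanishes for $k < \ell$ by Lemma~\ref{fundamental}.  Using Lemma~\ref{faces}(1) on the right side, we get
\[\sum_i \lambda_{\ell, i}\, \Phi_n(\ptop) \cap c_{\ell, i} = \del \Phi_{n - \ell + 1}(v).\]
Since $\Phi_n(\ptop)$ represents $\alpha_*[L]$, this contradicts the choice of the $c_{\ell, i}$.

Finally, if $\alpha_*[L] \neq 0$ then the term $k = 0$ contributes $1$ to $r(\alpha)$, so $H(V, \bar{d}) \neq 0$.
\end{proof}

\section{Floer theory machinery}\label{floer}

From now on $L$ is a monotone Lagrangian in $X$ with $N_L \geq 2$.  We first review the pearl complex, which was proposed by Oh and constructed by Biran and Cornea~\cite{BC07, BC09}.  For the signs we refer to~\cite[Appendix~A]{BC12} and~\cite{Zapolsky15}.  These signs are the only reason for the spin hypothesis, and when $\F = \Z/2$ everything said about orientations can be ignored.

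Keep the Morse function and metric from Section~\ref{simplices}, and write $\mathcal{D}(p)$ and $\mathcal{A}(p)$ for the descending and ascending manifolds of $p$.  Fix a generic $\omega$-compatible almost complex structure $J$, convex at infinity if $X$ is not closed.  By a \textbf{\emph{disc}} we mean a nonconstant $J$-holomorphic map $u : (D^2, \del D^2) \rightarrow (X, L)$.  A disc has positive area, so by monotonicity its Maslov index is at least $2$.

A \textbf{\emph{pearly trajectory}} from $p$ to $q$ is either a nonconstant flow line from $p$ to $q$, or a sequence of discs $u_1, \ldots, u_s$ such that
\begin{itemize}
\item $u_1(-1) \in \mathcal{D}(p)$ and $u_s(1) \in \mathcal{A}(q)$, and
\item for $i < s$, the flow of $-\nabla f$ carries $u_i(1)$ to $u_{i+1}(-1)$ in some positive time.
\end{itemize}
Each disc is taken up to the automorphisms of $D^2$ that fix $\pm 1$.  The class of the trajectory is $\beta = \sum [u_i] \in H_2(X, L; \Z)$, which is $0$ for a flow line.  Let $\mathcal{P}(p, q; \beta)$ be the space of pearly trajectories from $p$ to $q$ in class $\beta$.  Its expected dimension is
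\begin{equation}\label{dimension}
\delta = \ind(p) - \ind(q) + \mu(\beta) - 1,
\end{equation}
and we call its elements \textbf{\emph{rigid}} if $\delta = 0$.

\begin{theorem}[\cite{BC07, BC09}; signs from \cite{BC12, Zapolsky15}]\label{pearls}
For generic $J$ the following hold.
\begin{enumerate}
\item There are finitely many rigid trajectories.  Each has a sign, which for flow lines is the sign in the Morse complex.
\item If $\mathcal{P}(p, r; \beta)$ has $\delta = 1$, then it can be completed to a compact, oriented $1$-manifold with boundary, by adding limits in the sense of Gromov convergence.  The added interior points are configurations in which two consecutive discs touch.
\item Each pair $(\tau, \tau')$ of rigid trajectories, from $p$ to some $q$ and from $q$ to $r$, with total class $\beta$, occurs once in the boundary of this $1$-manifold.  Its boundary orientation is $\sign(\tau) \sign(\tau')$ times a sign that depends only on $p$, $r$, and $\beta$.
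\item There are no other boundary points unless $p = r$ and $\mu(\beta) = 2$.  In that case each trajectory has a single disc, and the remaining boundary points are the limits in which the two marked points of that disc collide.
\end{enumerate}
\end{theorem}

(In some conventions the signs of flow lines are modified by a factor depending only on the index.  Reorienting descending manifolds removes this difference.)  The exception in (4) arises as follows.  If a disc or sphere bubbles off to the side of a trajectory, then deleting it lowers $\delta$ by at least $2$.  What remains has negative expected dimension, so it can exist only if it is the constant trajectory at a critical point.

Counting rigid trajectories with their signs defines a differential on $V$.  We denote its homology by $QH(L; \F)$; it is the quantum homology of $L$ with the Novikov variable set equal to $1$.  It computes the Floer homology of $L$, which has the following consequence.

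\begin{theorem}[\cite{BC09, Zapolsky15}]\label{intersections}
If $\varphi$ is a compactly supported Hamiltonian diffeomorphism of $X$ and $\varphi(L)$ is transverse to $L$, then
\[\#(L \cap \varphi(L)) \geq \dim QH(L; \F).\]
In particular, $QH(L; \F) = 0$ if $L$ is displaceable.
\end{theorem}

We would like the pearly trajectories to define an upward deformation over $\F[\pi]$.  When $N_L \geq 3$ they do, and the result is a version of Damian's lifted Floer complex~\cite{Damian12}.  When $N_L = 2$ the \emph{square} condition can fail.  The purpose of this section is to show that it fails only inside an amenable subgroup.

\begin{lemma}\label{floer-goal}
There is a virtually abelian normal subgroup $K \subseteq \pi$ with the following properties.
\begin{enumerate}
\item $K$ is generated by elements that have finite conjugacy classes in $\pi$ and are boundaries of discs of Maslov index $2$.  In particular, $K$ is trivial if $N_L \geq 3$.
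\item For every homomorphism $\rho : \pi \rightarrow G$ that is trivial on $K$, the Morse matrix has an upward deformation $d$ with $H(V, \bar{d}) = QH(L; \F)$.
\end{enumerate}
\end{lemma}

The failure of the \emph{square} condition is the usual obstruction in monotone Floer theory, which goes back to Oh~\cite{Oh95}.  For local coefficients in characteristic $2$ it is worked out in~\cite{Damian12} and~\cite{Konstantinov17}, and the next two lemmas are versions of what is found there.  We include proofs in order to keep track of signs and labels.

For a class $\beta$ with $\mu(\beta) = 2$, let $\mathcal{M}(\beta)$ be the space of discs in class $\beta$ with one marked boundary point, up to reparametrization.  Let $\ev : \mathcal{M}(\beta) \rightarrow L$ be evaluation at the marked point.  We use the following standard facts for generic $J$; see~\cite{BC07, BC12}, and~\cite{Lazzarini11} for the simplicity of the discs.
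\begin{itemize}
\item All these discs are simple, and $\mathcal{M}(\beta)$ is an oriented $n$-manifold.  It is nonempty for only finitely many $\beta$.
\item Let $Z$ be the set of points of $L$ that lie on a $J$-holomorphic sphere of Chern number $1$.  The map $\ev$ is proper over $L \setminus Z$.  The set $Z$ is compact and is covered by smooth images of manifolds of dimension at most $n - 2$, so generic points and generic paths miss it.
\end{itemize}
Call $x \in L$ \textbf{\emph{regular}} if $x \notin Z$ and $x$ is a regular value of every $\ev$.  We may assume that $x_0$ and all critical points of $f$ are regular.  For regular $x$ and $\gamma \in \pi_1(L, x)$, set
\[\nu_x(\beta, \gamma) = \sum_u \sign(u) \in \F.\]
The sum is over the $u \in \mathcal{M}(\beta)$ with $\ev(u) = x$ whose boundary loop, traversed counterclockwise from the marked point, represents $\gamma$.  The sign of $u$ is the local degree of $\ev$.  We write $\nu$ for $\nu_{x_0}$.

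\begin{lemma}\label{counts}
For every path $\sigma$ from a regular point $x$ to a regular point $y$, and every $\gamma \in \pi_1(L, y)$, we have $\nu_x(\beta, \sigma \gamma \sigma^{-1}) = \nu_y(\beta, \gamma)$.  Consequently the set
\[S = \{\gamma \in \pi : \nu(\beta, \gamma) \neq 0 \text{ for some } \beta\}\]
is finite and invariant under conjugation.
\end{lemma}

\begin{proof}
Homotope $\sigma$, fixing its endpoints, so that it misses $Z$ and is transverse to $\ev$.  Then the pairs $(t, u)$ with $\ev(u) = \sigma(t)$ form a compact, oriented $1$-manifold, whose boundary consists of the discs through $y$ and, with opposite signs, the discs through $x$.  The conjugate of the boundary loop of $u$ by $\sigma|_{[0, t]}$ gives an element of $\pi_1(L, x)$, and this element is constant on each component.  Counting the boundary points of the components on which it equals $\sigma \gamma \sigma^{-1}$ proves the formula.  Taking $x = y = x_0$ shows that $S$ is invariant under conjugation.  It is finite because only finitely many discs of Maslov index $2$ have their marked point at $x_0$.
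\end{proof}

A pearly trajectory $\tau$ determines a path in $L$: follow the flow lines, and cross each disc along the counterclockwise boundary arc from $-1$ to $1$.  Let $g(\tau) \in \pi$ be the label of this path, and define
\[D(p, q) = \sum_\tau \sign(\tau)\, g(\tau) \in \F[\pi],\]
where the sum is over all rigid pearly trajectories from $p$ to $q$.

\begin{lemma}\label{square}
If $p \neq r$, then $\sum_q D(p, q) D(q, r) = 0$.  For $p = r$ we have
\[\sum_q D(p, q) D(q, p) = \sum_{\mu(\beta) = 2} s(p, \beta) \sum_{\gamma \in \pi} \nu(\beta, \gamma)\, (\gamma - 1),\]
for some signs $s(p, \beta) = \pm 1$.
\end{lemma}

\begin{proof}
Fix $\beta$ so that $\mathcal{P}(p, r; \beta)$ has $\delta = 1$, and consider its completion from Theorem~\ref{pearls}.  Under Gromov convergence the paths in $L$ converge after reparametrization.  For instance, when a disc splits into two discs that separate the marked points, its counterclockwise arc converges to the concatenation of their counterclockwise arcs.  So the label extends to a locally constant function on the completion, and its value at a boundary point $(\tau, \tau')$ is $g(\tau) g(\tau')$.  On each component the boundary orientations add up to zero.  Hence the sum over all boundary points of the orientation times the label is zero in $\F[\pi]$.

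By Theorem~\ref{pearls}(3), the broken trajectories contribute to this sum
\[\pm \sum_{(\tau, \tau')} \sign(\tau) \sign(\tau')\, g(\tau) g(\tau'),\]
which up to sign is the part of $\sum_q D(p, q) D(q, r)$ with total class $\beta$.  If $p \neq r$ there are no other boundary points, and adding over $\beta$ proves the first statement.

Now let $p = r$, so that $\mu(\beta) = 2$ by~\eqref{dimension}.  A disc with two distinct marked boundary points is an element of $\mathcal{M}(\beta)$ together with a point in the open arc complementary to the first marked point.  Thus such discs form $\mathcal{M}(\beta) \times (0, 1)$, where the second coordinate increases counterclockwise, and their orientation is the product orientation up to an overall sign.  Evaluation at the two marked points extends to a smooth map
\[(\ev_-, \ev_+) : \mathcal{M}(\beta) \times [0, 1] \rightarrow L \times L,\]
which equals $(\ev, \ev)$ at both ends of the interval.  The space $\mathcal{P}(p, p; \beta)$ is the preimage of $\mathcal{D}(p) \times \mathcal{A}(p)$ in $\mathcal{M}(\beta) \times (0, 1)$.  It has the preimage orientation, up to a sign that depends only on $p$ and $\beta$.

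The manifolds $\mathcal{D}(p)$ and $\mathcal{A}(p)$ meet only at $p$, they meet transversely there, and $p$ is regular.  So at each end of the interval, $(\ev, \ev)$ is transverse to $\mathcal{D}(p) \times \mathcal{A}(p)$ and the preimage is $\ev^{-1}(p)$.  It follows that each $u \in \ev^{-1}(p)$ gives exactly two boundary points of the kind in Theorem~\ref{pearls}(4), namely $(u, 0)$ and $(u, 1)$.  Their boundary orientations are $-s \cdot \sign(u)$ and $s \cdot \sign(u)$, where the sign $s$ does not depend on $u$.  At $(u, 0)$ the counterclockwise arc between the marked points has shrunk to a point, so the label is $1$.  At $(u, 1)$ the arc is the whole boundary of $u$, so the label is the boundary loop conjugated by $\sigma_p$.  By Lemma~\ref{counts}, applied to $\sigma_p$, these boundary points contribute in total
\[s \sum_{\gamma \in \pi} \nu(\beta, \gamma)\, (\gamma - 1).\]
This cancels the contribution of the broken trajectories, and adding over $\beta$ gives the second statement.
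\end{proof}

\begin{proof}[Proof of Lemma~\ref{floer-goal}]
Let $K$ be the subgroup generated by the set $S$ of Lemma~\ref{counts}.  Since $S$ is finite and invariant under conjugation, $K$ is normal and satisfies (1).  The kernel of the conjugation action of $K$ on $S$ has finite index in $K$, and it is central in $K$.  So $K$ is virtually abelian.

Given $\rho$ that is trivial on $K$, let $d(p, q)$ be the image of $D(p, q)$ in $\F[G]$.  By~\eqref{dimension}, a rigid trajectory from $p$ to $q$ that contains a disc has
\[\ind(q) = \ind(p) - 1 + \mu(\beta) > \ind(p).\]
This gives the \emph{Morse} condition.  For every $\beta$ and $\gamma$, either $\nu(\beta, \gamma) = 0$ or $\rho(\gamma) = 1$, so Lemma~\ref{square} gives the \emph{square} condition.  Applying $\varepsilon$ forgets the labels, and therefore $\bar{d}$ is the differential that defines $QH(L; \F)$.
\end{proof}

\section{Main theorem}\label{end}

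All of our results follow from the next theorem, which applies to a monotone Lagrangian in any $X$, displaceable or not.  It says that holomorphic discs cannot cancel the part of the homology of $L$ that is detected by the group $\pi_1(L)/K$.

\begin{theorem}\label{general}
Let $L$ be a closed, connected, monotone Lagrangian submanifold of $X$ with $N_L \geq 2$, and suppose that $L$ is spin or that $\F = \Z/2$.  Let $K \subseteq \pi_1(L)$ be the virtually abelian normal subgroup of Lemma~\ref{floer-goal}, and let $\alpha : L \rightarrow BG$ be any map that is trivial on $K$.  Then
\[\dim QH(L; \F) \geq \sum_{k = 0}^n \rank \Big( H^k(G; \F) \xrightarrow{\ \alpha_*[L] \, \cap \ } H_{n-k}(G; \F) \Big).\]
In particular, if $QH(L; \F) = 0$, then $\alpha_*[L] = 0$ in $H_n(G; \F)$.
\end{theorem}

\begin{proof}
Lemma~\ref{floer-goal} provides an upward deformation of the Morse matrix whose homology is $QH(L; \F)$.  Apply Lemma~\ref{simplices-goal} to it.
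\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
We take $\F = \C$.  Since $L$ is oriented, $N_L \geq 2$.  Suppose first that $QH(L; \C) = 0$.  By Theorem~\ref{intersections} this covers the displaceable case, and so the case $X = \C^n$.  Let $\alpha : L \rightarrow B(\pi/K)$ induce the quotient homomorphism.  By Theorem~\ref{general}, the class $\alpha_*[L]$ is zero with complex coefficients, and hence with real coefficients.  Gromov's mapping theorem~\cite[Section~3.1]{Gromov82} states that a map which is surjective on fundamental groups, with amenable kernel, preserves the simplicial norm of every real homology class.  The group $K$ is virtually abelian and therefore amenable, so
\[\Vert L \Vert = \Vert \alpha_*[L] \Vert = 0.\]

It remains to treat $X = \C P^n$ when $QH(L; \C) \neq 0$.  By a result of Auroux, Kontsevich, and Seidel (see \cite[Section~6]{Auroux07} and \cite[Section~2]{Sheridan16}), the nonvanishing of $QH(L; \C)$ implies that the total count $\sum_{\beta, \gamma} \nu(\beta, \gamma)$ is an eigenvalue of quantum multiplication by $c_1(X)$.  For $\C P^n$ these eigenvalues are $n + 1$ times the $(n+1)$st roots of unity.  So the total count is nonzero, and some $\ev : \mathcal{M}(\beta) \rightarrow L$ has nonzero degree.

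We finish with the observation of Evans and K\k{e}dra~\cite{EK14}.  There are no spheres of Chern number $1$ in $\C P^n$, so $\mathcal{M}(\beta)$ is a closed, oriented manifold.  Because the discs are simple, forgetting the marked point makes it an oriented circle bundle.  Each component therefore has a nontrivial circle action, and so has zero simplicial volume~\cite{Gromov82, Yano82}.  Some component maps to $L$ with nonzero degree, which implies $\Vert L \Vert = 0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{essential}]
We have $N_L \geq 2$ because $L$ is orientable, and $QH(L; \F) = 0$ because $L$ is displaceable.  If $K$ were trivial, then Theorem~\ref{general} applied to the classifying map would show that $L$ is not essential.  So the set $S$ of Lemma~\ref{counts} contains an element $\gamma \neq 1$.  It bounds a disc of Maslov index $2$, so $N_L = 2$.  Since $\pi_2(\C^n, L) \cong \pi$, we may regard $\mu/2$ as a homomorphism $\pi \rightarrow \Z$, and it sends $\gamma$ to $1$.  The centralizer of $\gamma$ has finite index in $\pi$, and it is the direct product of $\langle \gamma \rangle \cong \Z$ with the kernel of $\mu$ on that centralizer.  This proves (1).

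For (2), we have $\pi = \pi_1(L_1) * \pi_1(L_2)$.  In a free product of two nontrivial groups, every element other than $1$ has an infinite conjugacy class, unless the product is $\Z/2 * \Z/2$.  That group has no nonzero homomorphism to $\Z$.  So one summand, say $L_2$, is simply connected.  Set
\[w = \sum_{\beta, \gamma} \nu(\beta, \gamma)\, (\gamma - 1) \in \F[\pi].\]
By Lemma~\ref{counts}, $w$ is central.  It is nonzero, because $S$ contains an element other than $1$ and in $\C^n$ the class of a disc is determined by its boundary.

Let $\del_0$ and $\del_1$ be the $\F[\pi]$-linear maps given by the entries of $D$ that lower and raise the index by $1$, respectively.  Over $\Z/2$, the part of Lemma~\ref{square} with $\ind(p) = \ind(r)$ says that $\del_0 \del_1 + \del_1 \del_0$ is multiplication by $w$.  The homology of $\del_0$ is $H_*(\widetilde{L}; \F)$, so $w$ annihilates this homology.  On the other hand, $\widetilde{L}$ is the connected sum of $\widetilde{L}_1$ with copies of $L_2$ that are permuted freely and transitively by $\pi$.  So for $0 < k < n$, the module $H_k(\widetilde{L}; \F)$ contains the free module $\F[\pi] \otimes H_k(L_2; \F)$.  A nonzero element of $\F[\pi]$ cannot annihilate a nonzero free module, and we conclude that $H_k(L_2; \F) = 0$.
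\end{proof}

The terms with $k > 0$ in Theorem~\ref{general} give a lower bound of Arnold type, valid in every ambient manifold $X$.

\begin{corollary}\label{arnold}
Let $L$ be as in Theorem~\ref{general}.  Let $Q$ be a closed, connected, aspherical $n$-manifold, oriented unless $\F = \Z/2$, and let $h : L \rightarrow Q$ be a map whose degree is nonzero in $\F$.  Suppose that $N_L \geq 3$, or that every element of $\pi_1(Q)$ other than $1$ has an infinite conjugacy class.  Then for every compactly supported Hamiltonian diffeomorphism $\varphi$ with $\varphi(L)$ transverse to $L$, we have
\[\#(L \cap \varphi(L)) \geq \sum_{k = 0}^n \dim H_k(Q; \F).\]
\end{corollary}

\begin{proof}
We check that $h$ is trivial on $K$.  If $N_L \geq 3$, then $K$ itself is trivial.  In the other case, $h_* \pi$ has finite index in $\pi_1(Q)$ because the degree is nonzero.  So each generator of $K$ from Lemma~\ref{floer-goal}(1) maps to an element with a finite conjugacy class in $\pi_1(Q)$, and that element must be $1$.  Now apply Theorem~\ref{general} with $BG = Q$ and $\alpha = h$.  By Poincar\'e duality, the cap product with $h_*[L] = \deg(h) [Q]$ is an isomorphism in every degree, and Theorem~\ref{intersections} gives the inequality.
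\end{proof}

\end{document}
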